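\documentclass[12pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsfonts,amssymb,amsmath,amsthm}
\usepackage{geometry}
\usepackage[colorlinks,citecolor=blue]{hyperref}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\F}{\mathbb F}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cO}{\mathcal O}
\newcommand{\cR}{\mathcal R}
\newcommand{\cH}{\mathcal H}
\newcommand{\Fol}{\textup{F\o l}}
\newcommand{\St}{\operatorname{St}}
\newcommand{\rev}{\mathrm{rev}}

\begin{document}
\title[Isoperimetric Inequality on Universal Covers]{Isoperimetric Inequality and Heat Kernel Decay on Universal Covers of Closed Manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
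\subjclass[2020]{58J35, 20F69, 53C20, 20F10}
\keywords{Isoperimetric inequality, Sobolev inequality, heat kernel, F\o lner function, finitely presented group}

\begin{abstract}
We determine which isoperimetric inequalities, and which rates of heat kernel decay, are optimal on the universal cover of some closed Riemannian manifold. Beyond a fixed stretched-exponential threshold, and under a monotonicity condition, a rate occurs if and only if an algorithm can approximate it from one side. In particular, for $3/4<\gamma<1$, the decay $\exp(-t^\gamma)$ occurs exactly when $\gamma$ is right-computable. The proof constructs finitely presented amenable groups with prescribed F\o lner functions. It follows that no recursive function bounds the F\o lner functions of all such groups, which answers a question of Gromov.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

An isoperimetric inequality says how much boundary is needed to enclose a given volume. In Euclidean space the answer is a power of the volume, and the exponent records the dimension. On a general noncompact manifold the answer is a function, which is closely tied to the rate at which heat disperses.

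Let $M$ be a complete connected noncompact Riemannian manifold, and let $\Phi$ be non-decreasing. We consider the inequality
\begin{equation}\tag{$\mathrm{ISO}_\Phi$}\label{ISO}
 |\Omega|\le \Phi(|\Omega|)\,|\partial\Omega|
\end{equation}
for bounded smooth domains. It is equivalent to the case $p=1$ of the Sobolev-type inequality
\begin{equation}\tag{$\mathrm S^p_\Phi$}\label{Sp}
 \|f\|_p\le \Phi\bigl(|\{f\ne0\}|\bigr)\,\|\nabla f\|_p
\end{equation}
for compactly supported Lipschitz functions. Write $\Phi_p$ for the smallest non-decreasing function for which \eqref{Sp} holds, and put
\[
 h(t)=\|e^{-t\Delta}\|_{1\to\infty}=\sup_{x\in M}e^{-t\Delta}(x,x),
\]
where $\Delta\ge0$ is the Laplace--Beltrami operator. The choice $\Phi(v)=Cv^{1/n}$ gives the classical Sobolev inequalities \cite{BCLS}, and $\Phi_2$ governs the decay of $h$ \cite{Gri,CG}. The symbol $\asymp$ means comparability up to constant factors for large values of the variable.

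An isoperimetric inequality always forces the heat kernel to decay. Coulhon \cite{Cou} asked when the converse holds. In the scale of powers, He \cite{He} proved it for quadratically decaying Ricci curvature, assuming a Hardy inequality, volume comparison and a connectedness condition on the ends. We study the opposite regime, where the geometry repeats itself and the curvature need not decay at all. By a \emph{universal cover} we mean the noncompact universal cover of a closed Riemannian manifold.

For universal covers the scale of powers is rigid. Either the fundamental group is virtually nilpotent and $\Phi_p(v)\asymp v^{1/n}$ for an integer $n$, or $\Phi_p$ grows more slowly than every power \cite{Gro81,CSC}. In the second case the classical inequalities no longer distinguish one manifold from another. The basic question becomes the following: \emph{which functions $\Phi_1$ and $h$ occur?}

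Polycyclic fundamental groups of exponential growth give $\Phi_1(v)\asymp\log v$ and $-\log h(t)\asymp t^{1/3}$ \cite{Pit,Alex}. Faster decay is obtained from finitely presented metabelian groups \cite{PSC} and from groups of Houghton type \cite{SZ}. For arbitrary regular covers the inverse problem was solved by Brieussel and Zheng \cite{BZ}. They realize $\Phi_p(v)\asymp F^{-1}(\log v)$, $1\le p\le2$, whenever $F(r)/r$ is non-decreasing. Their deck groups are defined by infinite sequences of parameters, whereas a universal cover requires a finite presentation. There are only countably many finite presentations, so some further restriction must appear.

We identify this restriction. Call a continuous function $F:[1,\infty)\to[1,\infty)$ \emph{admissible} if $F(r)/r^a$ is non-decreasing for some $a>6$. For non-decreasing functions, write $F\simeq F_*$ if there is an integer $C$ such that $F(r)\le CF_*(Cr)$ and $F_*(r)\le CF(Cr)$ for all large integers $r$. A function $F_*\ge0$ on the positive integers is \emph{upper semicomputable} if the set of pairs $(r,y)$ with $y\in\mathbb Q$ and $F_*(r)<y$ is recursively enumerable. Our condition is
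\begin{equation}\tag{SC}\label{SC}
 F\simeq F_*\quad\text{for some non-decreasing upper semicomputable }F_*.
\end{equation}

\begin{theorem}\label{thm_main}
For an admissible function $F$, the following are equivalent.
\begin{enumerate}
 \item[(i)] $F$ satisfies \eqref{SC}.
 \item[(ii)] On some universal cover, $\Phi_1(v)\asymp F^{-1}(\log v)$.
 \item[(iii)] On some universal cover, $-\log h(t)\asymp F(r)$, where $t=r^2F(r)$.
\end{enumerate}
If they hold, then in every dimension at least four there is a single universal cover which satisfies \textup{(iii)} and has $\Phi_p(v)\asymp F^{-1}(\log v)$ for all $1\le p<\infty$.
\end{theorem}

A real number is \emph{right-computable} if the set of larger rationals is recursively enumerable. Every computable number has this property, and so do some non-computable ones.

\begin{corollary}\label{cor_exponent}
Let $3/4<\gamma<1$ and $\alpha>6$. Some universal cover satisfies $-\log h(t)\asymp t^\gamma$ if and only if $\gamma$ is right-computable. Some universal cover satisfies $\Phi_1(v)\asymp(\log v)^{1/\alpha}$ if and only if $\alpha$ is right-computable.
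\end{corollary}

For example, $\gamma=\pi/4$ occurs. Theorems of this kind were proved for Dehn functions by Sapir, Birget and Rips \cite{SBR}, and for entropies of shifts of finite type by Hochman and Meyerovitch \cite{HM}.

\bigskip

Theorem~\ref{thm_main} rests on a statement about groups. Let $G$ have a finite symmetric generating set $S$. For $f:G\to\mathbb R$ put $\|\nabla f\|_p^p=\sum_{g\in G,s\in S}|f(gs)-f(g)|^p$, and define
\[
 \Fol_p(r)=\inf\bigl\{|\operatorname{supp}f| : \|\nabla f\|_p<r^{-1}\|f\|_p\bigr\}.
\]
Up to rescaling $r$, the function $\Fol_1$ is the usual F\o lner function.

\begin{theorem}\label{thm_group}
Let $F$ be admissible and satisfy \eqref{SC}. There is a finitely presented group $G=N\rtimes\Z^{16}$, with $N$ locally finite, such that
\[
 \log\Fol_p\simeq F\qquad\text{for all }1\le p<\infty.
\]
\end{theorem}

F\o lner functions of finitely generated amenable groups can grow arbitrarily fast \cite{Er06}. Gromov \cite{Gro08} asked whether those of finitely presented amenable groups admit a universal recursive, or even primitive recursive, asymptotic bound. Cavaleri \cite{Cav} proved that each individual group has a recursive bound. No single bound works for all of them.

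\begin{corollary}\label{cor_Gromov}
For every recursive function $f$ there is a finitely presented elementary amenable group with $\Fol_1(r)\ge f(r)$ for all large $r$.
\end{corollary}

The usual way to obtain a finite presentation is Higman's embedding theorem. It introduces free subgroups, and then $\Phi_1$ is bounded. We must instead carry out an arbitrary computation inside an amenable group, at only polynomial cost in $\log\Fol_p$. To do so, we store two stacks in a pair of rational functions over a finite field, using the Frobenius map to push digits. The instructions of a two-stack machine then become finitely many relations in a locally finite algebra with an action of $\Z^8$. The group is built from a Steinberg group over this algebra.

Several ingredients come from earlier work. The ring $\F_q[z,z^{-1},(1+z)^{-1}]$ is Baumslag's device for obtaining finite presentations \cite{Bau}, and our cancellation of the abelian action along a product imitates Abels's group \cite{Abels}. Algorithmic problems were encoded in finitely presented solvable groups in \cite{Kh,BGS}. The presentation of the Steinberg group adapts \cite{KM}. The idea of placing finite quotients of a Kazhdan group at increasing scales is that of \cite{BZ}.

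The threshold $6$ comes from the construction, and we do not claim that it is optimal. In particular, we do not settle the range $1/3<\gamma\le3/4$. Nor does Theorem~\ref{thm_main} assert that (ii) and (iii) are equivalent on a given manifold.

\section{Preliminaries: F\o lner functions}

In this section $F$ is admissible, and $M$ is a universal cover with deck group $G$. For $C\ge1$ we have
\begin{equation}\label{eq_regular}
 CF(r)\le F(Cr),\qquad F^{-1}(Cy)\le CF^{-1}(y).
\end{equation}
The first two lemmas are standard; compare \cite{CSC,Gri,CG}.

\begin{lemma}\label{le_transfer}
For $1\le p<\infty$, we have $\Phi_p(v)\asymp F^{-1}(\log v)$ if and only if $\log\Fol_p\simeq F$.
\end{lemma}

\begin{proof}
Let $\varphi_p(v)$ be the supremum of $\|f\|_p/\|\nabla f\|_p$ over nonzero functions on $G$ supported on at most $v$ points. Then $\Fol_p(r)\le v$ if and only if $\varphi_p(v)>r$. By \eqref{eq_regular}, it suffices to prove
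\[
 c\,\varphi_p(cv)\le\Phi_p(v)\le C\varphi_p(Cv)+C
\]
for large $v$. We may work with nonnegative functions.

Choose $0\le\chi\in C_c^\infty(M)$ whose translates sum to one. Given $f$ on $G$, put $u(x)=\sum_gf(g)\chi(g^{-1}x)$. Then $\|u\|_p\ge c\|f\|_p$, $\|\nabla u\|_p\le C\|\nabla f\|_p$ and $|\{u\ne0\}|\le C|\operatorname{supp}f|$. This gives the first inequality.

Conversely, fix a bounded domain $B$ whose translates cover $M$. Given $u$ on $M$, let $f(g)$ be its least median on $gB$. If $f(g)\ne0$, then $u\ne0$ on at least half of $gB$. Hence $|\operatorname{supp}f|\le C|\{u\ne0\}|$. Apply the Poincar\'e inequality on the translates of a bounded connected smooth domain containing $B$ and all $sB$, $s\in S$. It gives $\|\nabla f\|_p\le C\|\nabla u\|_p$ and $\|u\|_p\le C\|f\|_p+C\|\nabla u\|_p$, as required.
\end{proof}

\begin{lemma}\label{le_heat}
We have $\Phi_2(v)\asymp F^{-1}(\log v)$ if and only if $-\log h(r^2F(r))\asymp F(r)$.
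\end{lemma}

\begin{proof}
For $t\ge1$ and $v>0$,
\begin{equation}\label{eq_heat}
 v^{-1}e^{-t/\Phi_2(v)^2}\le h(t)\le 2v^{-1}+h(1)e^{-(t-1)/\Phi_2(v)^2}.
\end{equation}
Indeed, if $\|f\|_2=1$ and $|\{f\ne0\}|\le v$, Jensen's inequality gives $vh(t)\ge\langle e^{-t\Delta}f,f\rangle\ge\exp(-t\|\nabla f\|_2^2)$. For the upper bound, let $f=e^{-t\Delta/2}(x,\cdot)$ and $u(t)=\|f\|_2^2=e^{-t\Delta}(x,x)$. From $f^2\le(f-1/v)_+^2+2f/v$ and $\|f\|_1\le1$ we get $u\le-\Phi_2(v)^2u'+2/v$. Integrate this inequality from $1$ to $t$.

Now put $t=r^2F(r)$. The direct implication follows from \eqref{eq_heat} with $\log v=F(r)$. Conversely, suppose $cF(r)\le-\log h(t)\le CF(r)$. Taking $\log v=cF(r)/2$ in the lower bound gives $\Phi_2(v)\lesssim r$. Taking $\log v=2CF(r)$ in the upper bound gives $\Phi_2(v)\gtrsim r$. We conclude by \eqref{eq_regular}.
\end{proof}

The next lemma explains the condition \eqref{SC}. For $p=1$ the idea is in \cite{Cav}.

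\begin{lemma}\label{le_necessary}
If $G$ is finitely presented and amenable, then $\log\Fol_1$ and $\log\Fol_2$ are upper semicomputable.
\end{lemma}

\begin{proof}
Let $p\in\{1,2\}$. Consider words $w_1,\dots,w_v$ in the generators, positive rationals $f_1,\dots,f_v$, and partial injections $\theta_s$ of $\{1,\dots,v\}$, $s\in S$. Call these data a certificate for $(r,v)$ if $w_is=w_{\theta_s(i)}$ in $G$ whenever $\theta_s(i)$ is defined, and
\[
 \sum_{s\in S}\Bigl(\sum_{i\in\operatorname{dom}\theta_s}|f_{\theta_s(i)}-f_i|^p
 +\sum_{i\notin\operatorname{dom}\theta_s}f_i^p
 +\sum_{i\notin\operatorname{ran}\theta_s}f_i^p\Bigr)<r^{-p}\sum_if_i^p.
\]
Certificates can be enumerated, since equalities in $G$ can. The words need not represent distinct elements, so we set $f(g)=(\sum_{w_i=g}f_i^p)^{1/p}$. By the triangle inequality in $\ell^p$, the left side above is at least $\|\nabla f\|_p^p$. Thus a certificate proves $\Fol_p(r)\le v$. Conversely, rational approximation of a nonnegative test function gives a certificate with $v=\Fol_p(r)$.
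\end{proof}

For lower bounds we use a form of the Loomis--Whitney inequality. Arguments of this kind for F\o lner functions go back to Erschler \cite{Er03}.

\begin{lemma}\label{le_entropy}
Let $K_1,\dots,K_l$ be nontrivial finite subgroups of $G$ which generate their direct product. Let $U\subset G$ be finite and nonempty, with $|Ug\triangle U|\le|U|/2$ for every $g\in\bigcup_iK_i$. Then
\[
 \log|U|\ge\frac34\sum_i\log|K_i|.
\]
\end{lemma}

\begin{proof}
Let $u$ be uniformly distributed on $U$, and put $\nu_i=|U\cap uK_i|$. The hypothesis gives $\mathbb E(\nu_i-1)\ge\frac34(|K_i|-1)$. By concavity of the logarithm on $[1,|K_i|]$, the conditional entropy satisfies
\[
 \mathrm H(u\mid uK_i)=\mathbb E\log\nu_i\ge\tfrac34\log|K_i|.
\]
Write $K^i=K_1\cdots K_i$ and $K^0=\{1\}$. The coset $uK_i$ determines $uK^i$, and $uK_i\cap uK^{i-1}=\{u\}$. Therefore
\[
 \log|U|\ge\sum_i\mathrm H(uK^{i-1}\mid uK^i)\ge\sum_i\mathrm H(uK^{i-1}\mid uK_i)=\sum_i\mathrm H(u\mid uK_i).\qedhere
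\]
\end{proof}

\section{A machine with two stacks}

Fix an admissible $F$ and a function $F_*$ as in \eqref{SC}. Let $q=41$ and $\F=\F_q$. Vector spaces and tensor products are over $\F$. For $n\ge0$ put
\[
 \rho_n=q^{\lfloor n/2\rfloor},\qquad m(n)=1+\lfloor\rho_n^{-6}F_*(\rho_n)\rfloor.
\]
Let $A$ be the algebra without unit generated by $x_0,x_1,\dots$, subject to
\[
 x_nx_{n'}=0\quad(n\ne n'),\qquad x_n^{m(n)+1}=0.
\]
Let $A_n$ be the nilpotent subalgebra generated by $x_0,\dots,x_n$. A superscript $+$ means that a unit is adjoined. By admissibility, $\rho_n^{-6}F(C\rho_n)$ grows at least geometrically. Hence
\begin{equation}\label{eq_dimA}
 \dim A_n^+=1+\sum_{j\le n}m(j)\le C\rho_n^{-6}F(C\rho_n).
\end{equation}

A \emph{code} is a finite word in two letters $\sigma,\#$. Its reversal is denoted by $w^\rev$. Every code has a unique expression $w=\sigma^{n_1}\#\cdots\#\sigma^{n_j}$ with $j\ge1$ and $n_i\ge0$. We put $x(w)=x_{n_1}\cdots x_{n_j}$, so that
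\begin{equation}\label{eq_code}
 x(w\#w')=x(w)x(w').
\end{equation}
The set $\{w:x(w)=0\}$ is recursively enumerable. This is the only use of semicomputability in the construction.

\subsection{Rational functions as infinite words}

Let $\cO=\F[z,z^{-1},(1+z)^{-1}]$. Choose a basis $b_0,\dots,b_{q-1}$ of the polynomials of degree less than $q$, with
\[
 b_0=1,\qquad b_1=z^{q-1},\qquad b_2=(1+z)^{q-1}.
\]
Let $\mathcal W$ be the set of infinite words in the digits $0,\dots,q-1$ which end in one of the constant words $\bar0,\bar1,\bar2$. Such a word has \emph{height at most $k$} if it is constant after its first $k$ digits. We assign an element of $\cO$ to each word by
\[
 \bar0=1,\qquad\bar1=z^{-1},\qquad\bar2=(1+z)^{-1},\qquad d\xi=b_d\,\xi^q,
\]
where $d\xi$ is the word $\xi$ preceded by the digit $d$. The choice of $b_0,b_1,b_2$ makes this consistent.

\begin{lemma}\label{le_basis}
The words of height at most $k$ form a basis of
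\[
 \{g\,(z+z^2)^{-q^k}: g\in\F[z],\ \deg g<3q^k\}.
\]
Consequently, $\mathcal W$ is a basis of $\cO$.
\end{lemma}

\begin{proof}
Recall that $f(z)^q=f(z^q)$. The products $b_{d_0}b_{d_1}^q\cdots b_{d_{k-1}}^{q^{k-1}}$ therefore form a basis of the polynomials of degree less than $q^k$. The three constant words, multiplied by $z+z^2$, form a basis of the polynomials of degree at most two. Raise the second basis to the power $q^k$ and multiply it by the first.
\end{proof}

\subsection{The machine}

\begin{definition}
Given a finite set of states, a \emph{configuration} is a triple $(s,\xi,\eta)$, where $s$ is a state and $\xi,\eta\in\mathcal W$. A \emph{machine} is a finite list of instructions of the forms
\begin{align}
 (s,\alpha\xi,\beta\eta)&\to(s',\alpha'\xi,\beta'\eta)\quad\text{or}\quad(s,\alpha\xi,\beta\eta)\to0,\tag{I}\label{I}\\
 (s,\bar\imath,\eta)&\to(s',\bar0,\eta),\tag{II}\label{II}\\
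 (s,\xi,\bar\imath)&\to(s',\xi,\bar0).\tag{III}\label{III}
\end{align}
Here $\alpha,\beta,\alpha',\beta'$ are fixed strings of at most one digit, $i\in\{0,1,2\}$ is fixed, and $\xi,\eta$ range over $\mathcal W$. An instruction with right side $0$ \emph{aborts}. A map $\omega$ from configurations to a vector space is \emph{invariant} if it takes equal values on the two sides of every instruction, with $\omega(0)=0$.
\end{definition}

All configurations will contribute to the size of our group, including those that no intended computation reaches. The next lemma therefore controls all of them.

\begin{lemma}\label{le_machine}
There are a machine with two distinguished states $s_0,s_\#$, a configuration $c_w$ for each code $w$, and a map $\xi\mapsto\langle\xi\rangle$ from $\mathcal W$ to codes, with the following properties.
\begin{enumerate}
 \item The code $\langle\bar0\rangle$ is empty. Every code $w$ equals $\langle\xi\rangle$ for some $\xi\in\mathcal W$ which is a polynomial of degree less than $q^{|w|}$.
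 \item There is an invariant map $\omega_A$ with values in $A$ such that $\omega_A(c_w)=x(w)$.
\end{enumerate}
Moreover, every invariant map $\omega$ satisfies the following.
\begin{enumerate}
 \setcounter{enumi}{2}
 \item If $x(w)=0$, then $\omega(c_w)=0$.
 \item If $\xi,\eta$ have height at most $k$, then $\omega(s,\xi,\eta)$ is zero or equals $\omega(c_w)$ for some $w$ with $|w|\le2k+1$.
 \item If $w=\langle\xi\rangle^\rev$ and $w'=\langle\eta\rangle$, then
 \[
 \omega(s_0,0\xi,0\eta)=\omega(c_{ww'}),\qquad\omega(s_\#,0\xi,0\eta)=\omega(c_{w\#w'}).
 \]
\end{enumerate}
\end{lemma}

\begin{proof}
Take a deterministic Turing machine $\mathsf T$, with a one-sided tape and alphabet $\{\sigma,\#,\square\}$, which halts on the input $w$ exactly when $x(w)=0$. Here $\square$ is the blank. A \emph{cell} consists of an input symbol and a work symbol from this alphabet, a position bit, and a clock bit. Assign distinct digits larger than $2$ to the $36$ cells, and call the other digits \emph{markers}. A cell is \emph{plain} if its work symbol is blank and both bits are zero.

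Every $\xi\in\mathcal W$ starts with a finite string of cells followed by a marker. Let $\langle\xi\rangle$ list the nonblank input symbols of this string. A string of plain cells followed by $\bar0$ proves (1). The \emph{tape} of $(s,\xi,\eta)$ is the string of $\xi$, reversed, followed by the string of $\eta$. The head lies between the two strings. The \emph{input} of the configuration is $\langle\xi\rangle^\rev\langle\eta\rangle$.

We use two operations. In a \emph{pass}, the head moves in one direction until it meets a marker. Along the way it acts as a deterministic finite automaton which may rewrite or delete cells. A pass is described by instructions \eqref{I}, and it ends wherever it is started. A \emph{reset} of the first stack is described by
\[
 (s,d\xi,\eta)\to(s,\xi,\eta)\quad(0\le d<q),\qquad(s,\bar\imath,\eta)\to(s',\bar0,\eta)\quad(i=0,1,2).
\]
Invariance under these instructions is equivalent to $\omega(s,\xi,\eta)=\omega(s',\bar0,\eta)$ for all $\xi,\eta$. We therefore treat a reset as one deterministic step. The second stack is reset in the same way, using \eqref{III}. The machine has two routines.

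\emph{Clean.} Pass to the left and reset the first stack. Pass to the right, deleting cells with blank input symbol and making the others plain. Reset the second stack, and start the routine again. One complete round, started with input $w$, ends in a configuration which depends only on $w$. This is $c_w$. Further rounds return to $c_w$.

\emph{Test.} Pass to the left. Then pass to the right, copying input symbols to work symbols and setting the position bit of the first cell only. Go to Clean unless the input symbols form a word $w\square^j$. Otherwise simulate $\mathsf T$ on the work symbols, storing its state in the finite control. Each round of the simulation uses a bounded number of passes. It aborts if $\mathsf T$ has halted. If not, it changes one clock bit from one to zero and performs one step of $\mathsf T$. It goes to Clean if no clock bit is available, if the position is not marked exactly once, or if the step would leave the tape.

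In state $s_\#$ the machine removes the first digit of each stack, inserts a plain cell with input symbol $\#$ at the head, and goes to Clean. In state $s_0$ it removes the first digit of each stack and goes \emph{either} to Clean \emph{or} to Test. This is the only nondeterministic choice. No instruction leads to $s_0$ or $s_\#$.

Each complete round of the simulation consumes a clock bit. Hence every run, from any configuration, aborts or reaches a unique $c_w$. Neither routine lengthens the tape. This proves (4), and the instructions leading to Clean give (5).

Suppose $x(w)=0$. Let $\eta$ carry the input $w$, followed by sufficiently many blank cells with clock bit one. From $(s_0,\bar0,0\eta)$, one choice reaches $c_w$ and the other aborts. This proves (3).

Finally, define $\omega_A$ to be $0$ if the run aborts, and $x(w)$ if it reaches $c_w$. The two choices at $s_0$ give the same value. Indeed, Test preserves the input $w$, and when started at its beginning it aborts only if $x(w)=0$. This proves (2).
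\end{proof}

\section{A locally finite algebra}

\subsection{Instructions as submodules}

Let $E$ be a direct sum of copies of $\cO\otimes\cO$: one copy $E_s$ for each state, and one copy $E_\iota$ for each instruction $\iota$ of type \eqref{I}. By Lemma~\ref{le_basis}, the configurations form a basis of $\bigoplus_sE_s$. On $E_\iota$ define linear maps by
\[
 \partial_-(\xi\otimes\eta)=(s,\alpha\xi,\beta\eta),\qquad
 \partial_+(\xi\otimes\eta)=(s',\alpha'\xi,\beta'\eta).
\]
If $\iota$ aborts, put $\partial_+=0$ and regard $\alpha',\beta'$ as empty.

We give $E$ four commuting $\cO$-module structures, written $f\mapsto f_{(i)}$. On $E_\iota$, the operators $f_{(1)},\dots,f_{(4)}$ are multiplication by
\[
 f^{q^{1-|\alpha|}}\otimes1,\qquad1\otimes f^{q^{1-|\beta|}},\qquad f^{q^{1-|\alpha'|}}\otimes1,\qquad1\otimes f^{q^{1-|\beta'|}},
\]
respectively. On $E_s$ we use the same formulas with all four strings empty. Since $\cO$ is finite over its subring of $q$th powers, $E$ is finitely generated for the structures $1,2$ together, and also for $3,4$ together. Prefixing a digit $d$ is the linear map $g\mapsto b_dg^q$. Hence $\partial_-$ is linear for the structures $1,2$, and $\partial_+$ is linear for $3,4$.

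Put $Y_\pm=\{e-\partial_\pm e:e\in\bigoplus_\iota E_\iota\}$. Let $Y_4$ be spanned by the differences between the two sides of the instructions \eqref{II}, and define $Y_1$ likewise from \eqref{III}. Then $Y_-,Y_+,Y_1,Y_4$ are finitely generated modules for the sets of structures $\{1,2\}$, $\{3,4\}$, $\{1\}$, $\{4\}$, respectively. Invariant maps correspond exactly to linear maps on $E$ which vanish on these four subspaces. We extend $\omega_A$ to $E$ accordingly.

Let $e_0=(s_0,\bar0,\bar0)$ and $e_\#=(s_\#,\bar0,\bar0)$. Since $\xi^q=0\xi$, we have
\begin{equation}\label{eq_entry}
 \xi_{(1)}\eta_{(2)}e_0=\xi_{(1)}\eta_{(4)}e_0=(s_0,0\xi,0\eta)\qquad(\xi,\eta\in\mathcal W),
\end{equation}
and similarly for $e_\#$.

\subsection{Generators and relations}

For $1\le i\le4$, let $V_i=\{a_i(f):f\in\cO\}$ be a copy of $\cO$, and abbreviate $a_i(1)$ to $a_i$. Put
\[
 V=V_1\oplus V_2\oplus E\oplus V_3\oplus V_4.
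\]
The group $D=\{z^i(1+z)^j:i,j\in\Z\}\cong\Z^2$ spans $\cO$. Let $D^4$ act on $V$ as follows. An element $\delta$ of the $i$th factor acts by $\delta_{(i)}$ on $E$, by $a_i(f)\mapsto a_i(\delta^{-1}f)$ on $V_i$, and trivially on the other summands. This action extends to the tensor algebra $T(V)$.

Define $\cR=T(V)/I$ by the following relations, for $f,g\in\cO$ and $e\in E$.
\begin{itemize}
 \item[(R1)] The product $WW'$ of two of the five summands is zero unless $W'$ immediately follows $W$ in the cyclic order $V_1,V_2,E,V_3,V_4$.
 \item[(R2)] Arguments can be moved onto $E$:
 \begin{align*}
 a_2(f)\,e&=a_2\cdot f_{(2)}e,& a_1(f)\,a_2\,e&=a_1a_2\cdot f_{(1)}e,\\
 e\,a_3(f)&=f_{(3)}e\cdot a_3,& e\,a_3\,a_4(f)&=f_{(4)}e\cdot a_3a_4.
 \end{align*}
 \item[(R3)] $Y_-a_3a_4=a_1a_2Y_+=a_2Y_1a_3a_4=a_1a_2Y_4a_3=0$.
 \item[(R4)] $a_2\cdot f_{(1)}e_0\cdot a_3a_4a_1a_2\cdot g_{(4)}e_0\cdot a_3=a_2\cdot f_{(1)}g_{(4)}e_\#\cdot a_3$.
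\end{itemize}

\begin{lemma}\label{le_orbits}
The ideal $I$ is $D^4$-invariant and is generated by finitely many $D^4$-orbits.
\end{lemma}

\begin{proof}
Under the diagonal action on $\cO\otimes\cO$, the image of $\F[D]$ contains the sum and the product of $z\otimes1$ and $1\otimes z$. These two elements are thus integral over that image. They also generate $\cO\otimes\cO$ as an algebra over it. Hence $\cO\otimes\cO$ is a finitely generated $D$-module, and $V_i\otimes V_i$ and $E\otimes E$ are finitely generated $D^4$-modules.

The modules $V_i\otimes V_j$, $i\ne j$, are cyclic. In $V_1\otimes V_2\otimes E$, the subspace $a_1\otimes a_2\otimes E$ is finitely generated under the last two factors of $D^4$. Its translates under the first two span the whole module. The same argument applies to $V_i\otimes E$, $E\otimes V_i$ and $E\otimes V_3\otimes V_4$. So (R1) and (R2) lie in a finitely generated module over the Noetherian ring $\F[D^4]$. Their translates are consequences of the same relations, and finitely many orbits suffice for them.

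Modulo (R2), the action of the $i$th factor on an element $e$ cancels against its action on an $a_i$ attached to $e$. For example, $(\delta_1,\dots,\delta_4)$ sends $ea_3a_4$ to $(\delta_1)_{(1)}(\delta_2)_{(2)}e\cdot a_3a_4$. Each family in (R3) is therefore invariant, and is spanned by the orbits coming from module generators of the corresponding $Y$. Similarly, (R4) is spanned by the orbit of its instance $f=g=1$.
\end{proof}

We shall also use the right $\cR$-module
\[
 J=\cR/(V_2+E+V_3+V_4)\cR,
\]
whose canonical generator is denoted by $\mathbf1$.

\begin{lemma}\label{le_model}
The algebra $A$ embeds in $\cR$ in such a way that
\begin{equation}\label{eq_loop}
 a_1a_2\,e\,a_3a_4=\omega_A(e)\qquad(e\in E).
\end{equation}
Moreover, the linear map $A^+\otimes\cO\otimes\cO\to J$ given by $y\otimes f\otimes g\mapsto\mathbf1\,y\,a_1(f)a_2(g)$ is injective.
\end{lemma}

\begin{proof}
By (R3), $\omega(e)=a_1a_2ea_3a_4$ defines an invariant map. Multiply (R4) by $a_1$ on the left and $a_4$ on the right. By \eqref{eq_entry} and Lemma~\ref{le_machine}(1),(5), this gives $\omega(c_w)\omega(c_{w'})=\omega(c_{w\#w'})$. Together with Lemma~\ref{le_machine}(3), it shows that $x(w)\mapsto\omega(c_w)$ defines a homomorphism $A\to\cR$. Every run aborts or reaches some $c_w$, so this homomorphism sends $\omega_A(e)$ to $\omega(e)$ for all $e$.

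For injectivity, we construct a right $\cR$-module $\cH_0\oplus\dots\oplus\cH_4$, where
\begin{gather*}
 \cH_0=A^+,\qquad\cH_1=A^+\otimes\cO,\qquad\cH_2=A^+\otimes\cO\otimes\cO,\\
 \cH_3=\operatorname{Hom}(\cO\otimes\cO,A^+),\qquad\cH_4=\operatorname{Hom}(\cO,A^+).
\end{gather*}
The five summands of $V$ act in turn along $\cH_0\to\cH_1\to\dots\to\cH_4\to\cH_0$, and by zero elsewhere. The elements $a_1(f)$ and $a_2(f)$ append the tensor factor $f$. The element $e$ sends $y\otimes f\otimes g$ to
\[
 f'\otimes g'\longmapsto y\,\omega_A\bigl(f_{(1)}g_{(2)}f'_{(3)}g'_{(4)}e\bigr).
\]
The elements $a_3(f)$ and $a_4(f)$ substitute $f$ for the first remaining variable.

Relations (R1) and (R2) hold by definition. Relations (R3) hold because each $Y$ lies in $\ker\omega_A$ and is a module for precisely those structures $i$ for which $a_i$ is absent from the relation. Relation (R4) reduces to
\[
 \omega_A(f_{(1)}e_0)\,\omega_A(g_{(4)}e_0)=\omega_A(f_{(1)}g_{(4)}e_\#).
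\]
For $f,g\in\mathcal W$ this follows from \eqref{eq_code}, \eqref{eq_entry} and Lemma~\ref{le_machine}(5). It then holds in general by bilinearity.

The element $\omega(e)$ acts on $\cH_0$ as multiplication by $\omega_A(e)$, so $A\to\cR$ is injective. Finally, $\mathbf1\mapsto1\in\cH_0$ defines a module map on $J$. It sends $\mathbf1ya_1(f)a_2(g)$ to $y\otimes f\otimes g\in\cH_2$.
\end{proof}

\subsection{Growth}

For an integer $L\ge1$, let $\cO(L)\subset\cO$ consist of the functions with poles of order at most $L$ at $0,-1,\infty$. It has dimension $3L+1$. Define $E(L)$ and $V(L)$ by replacing each copy of $\cO$ with $\cO(L)$. Let $\cR(L)$ be the unital subalgebra generated by $V(L)$, and put $J(L)=\mathbf1\cR(L)$.

\begin{lemma}\label{le_growth}
The ideal of $\cR(L)$ generated by $V(L)$ is nilpotent, and
\[
 \dim\cR(L)\le CL^{-2}F(CL),\qquad\dim J(L)\le CL^{-4}F(CL).
\]
\end{lemma}

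\begin{proof}
By (R1), a nonzero product of elements from the five summands of $V(L)$ follows their cyclic order. It thus has the form $u\,\ell_1\cdots\ell_j\,u'$. Here each $\ell_i$ has type $V_1V_2EV_3V_4$, and the types of $u,u'$ are proper, possibly empty, segments of this word.

In a segment containing $E$, relations (R2) move all arguments onto that factor, which then lies in $E(CL)$. A segment without $E$ has at most two factors. Hence the possible $u$, and the possible $u'$, span spaces of dimension at most $CL^2$.

By \eqref{eq_loop}, each $\ell_i$ lies in $\omega_A(E(CL))$. On $E_\iota$ we have $\omega_A=\omega_A\partial_-$, and $\partial_-$ raises heights by at most one. Lemmas~\ref{le_basis} and~\ref{le_machine}(4) therefore give $\ell_i\in A_n$, where $n=2\lceil\log_qL\rceil+C$. Since $A_n$ is nilpotent, sufficiently long products vanish. We also obtain $\dim\cR(L)\le CL^4\dim A_n^+$.

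A nonempty product which survives in $J$ starts with $V_1$, so there we may take $u$ empty. Thus $\dim J(L)\le CL^2\dim A_n^+$. Now use \eqref{eq_dimA} and $\rho_n\asymp L$.
\end{proof}

\section{Isoperimetric inequality on the group}

Let $P=\cO^{\otimes4}$, with a second copy of $D^4$ acting by multiplication. The group $Q=D^8\cong\Z^{16}$ then acts compatibly on $\cR$ and on the right $\cR$-module $P\otimes J$. Write $[a,b]=aba^{-1}b^{-1}$.

Let $N$ be generated by symbols $X_{ij}(y)$, where $0\le i\le5$, $1\le j\le5$ and $i\ne j$. Here $y\in\cR$ if $i\ge1$, and $y\in P\otimes J$ if $i=0$. The relations are
\begin{align}
 X_{ij}(y)X_{ij}(y')&=X_{ij}(y+y'),\tag{St1}\label{St1}\\
 [X_{ij}(y),X_{kl}(y')]&=1\qquad(j\ne k,\ i\ne l),\tag{St2}\label{St2}\\
 [X_{ij}(y),X_{jk}(y')]&=X_{ik}(yy')\qquad(i\ne k).\tag{St3}\label{St3}
\end{align}
Without the index $0$, they define the Steinberg group $\St_5(\cR)$. With it, they define
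\[
 N=(P\otimes J)^5\rtimes\St_5(\cR),
\]
where the action on rows is by elementary matrices. Our group is $G=N\rtimes Q$. The rows are included so that their size, which we can compute, dominates our upper bound for the Steinberg part.

We use three published results.
\begin{itemize}
 \item[(F1)] Let $W$ be a finitely generated $\Z[Q]$-module. Suppose that for every nonzero homomorphism $\chi:Q\to\mathbb R$, it is finitely generated over at least one of the monoids $\{\chi\ge0\}$ and $\{\chi\le0\}$. Then $W\rtimes Q$ is finitely presented \cite[Theorem~A]{BS}.
 \item[(F2)] If $\mathcal B$ is a finite unital ring, the kernel of $\St_5(\mathcal B)\to\mathrm{GL}_5(\mathcal B)$ is central. This follows from injective stability for rings of stable rank one \cite{vdK} and centrality of stable $K_2$ \cite[Theorem~5.1]{Mil}. In particular, $\St_5(\mathcal B)$ is finite, being a perfect central extension of a finite group.
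 \item[(F3)] For the polynomial ring $\F[x]$, the group $\St_5(\F[x])$ has Kazhdan's property (T) \cite[Section~6]{EJ}.
\end{itemize}

\subsection{Finite presentation}

\begin{lemma}\label{le_tame}
If $W$ is a finite direct sum of modules from the list $\F,V_1,\dots,V_4,E,P$, then $W\rtimes Q$ is finitely presented.
\end{lemma}

\begin{proof}
We verify the hypothesis of (F1). Suppose that a finitely generated module is annihilated by an element of $\F[Q]$ on whose support $\chi$ has a unique minimum. Then the identity operator is a combination of group elements with $\chi>0$. Iterating, we see that the module is finitely generated over $\{\chi\ge0\}$.

Now suppose that $\chi\ne0$, that a module $W'$ from the list is not finitely generated over $\{\chi\ge0\}$, and that a module $W''$ from the list is not finitely generated over $\{\chi\le0\}$. Using the elements $1-\delta$, we find that $\chi$ vanishes on every factor $D$ which acts trivially on $W'$ or on $W''$.

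Assume $W'=W''$. Each remaining factor has a basis $\delta,\delta'$ such that $1+\delta-\delta'$ annihilates $W'$. Among the numbers $0,\chi(\delta),\chi(\delta')$, both the minimum and the maximum must be attained twice. All three are then zero, so $\chi=0$, a contradiction.

Assume $W'\ne W''$. Some factor must act nontrivially on both, so $\{W',W''\}=\{V_i,E\}$ and $\chi$ vanishes outside the $i$th factor. But then $E$ is finitely generated over $\ker\chi$, again a contradiction.
\end{proof}

\begin{proposition}\label{prop_fp}
The group $G$ is finitely presented.
\end{proposition}

\begin{proof}
Define $\widetilde N$ like $N$, with $T(V)$ in place of both $\cR$ and $J$. Put $W_{ij}=\F\oplus V$ for $i\ge1$, and $W_{0j}=P$. By Lemma~\ref{le_appendix}, $\widetilde N$ is presented by the generators $X_{ij}(y)$ with $y\in W_{ij}$, the relations \eqref{St1} and \eqref{St2} among them, and those relations \eqref{St3} in which one argument is the scalar $1\in\F$.

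In $\widetilde N\rtimes Q$, the first two families, together with the relations of $Q$ and its action, are the defining relations of finitely many groups $(W_{ij}\oplus W_{kl})\rtimes Q$. By Lemma~\ref{le_tame}, finitely many generators and relations suffice for them. Once they are imposed, the set of $y$ satisfying $[X_{ij}(1),X_{jk}(y)]=X_{ik}(y)$ is a $Q$-submodule, because $X_{ik}$ commutes with $X_{jk}$. It is enough to impose this relation on module generators. The same holds when the second argument is $1$. Hence $\widetilde N\rtimes Q$ is finitely presented.

To obtain $G$, we kill $X_{ij}(I)$ for $i\ge1$, and $X_{0j}(y)$ for $y$ in
\[
 P\otimes I+P\otimes(V_2+E+V_3+V_4)T(V).
\]
Commutators \eqref{St3} multiply arguments, and conjugation by $Q$ translates them. So it suffices to kill representatives of the orbits in Lemma~\ref{le_orbits}, and generators of the finitely generated $Q$-module $P\otimes(V_2+E+V_3+V_4)$.
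\end{proof}

Fix a symmetric generating set $S$ consisting, up to inverses, of a basis of $Q$ and elements $X_{ij}(y)$, with $y$ in finite generating sets of the modules $W_{ij}$.

\subsection{The upper bound}

\begin{lemma}\label{le_order}
Let $\mathcal B=\F\oplus\mathcal I$ be a finite-dimensional algebra, where $\mathcal I$ is a nilpotent ideal. If $\mathcal B$ is generated as a unital algebra by $k\ge1$ elements of $\mathcal I$, then
\[
 \log|\St_5(\mathcal B)|\le Ck\dim\mathcal B,
\]
with an absolute constant $C$.
\end{lemma}

\begin{proof}
The case $\mathcal I=0$ follows from (F2). Otherwise choose $0\ne y\in\mathcal I$ with $y\mathcal I=\mathcal Iy=0$. The kernel $K$ of $\St_5(\mathcal B)\to\St_5(\mathcal B/\F y)$ is the normal closure of the elements $X_{ij}(y)$. By induction, it suffices to show $\log|K|\le Ck$.

Let $K_0$ be generated by the conjugates of these elements under the group generated by all $X_{ij}(1)$. It lies in the image of the fixed finite group $\St_5(\F[\epsilon]/(\epsilon^2))$, so $|K_0|\le C$. Its image in $\mathrm{GL}_5(\mathcal B)$ lies in $1+y\,\mathrm{Mat}_5(\F)$.

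Let $g\in K_0$, and let $u$ be one of the $k$ generators. Since $yu=uy=0$, the commutator $[g,X_{ij}(u)]$ maps to the identity matrix. By (F2) it is central, and its order divides $q$ because $X_{ij}(u)^q=1$. These commutators generate a central subgroup $Z$ with $\log|Z|\le Ck$. The group $K_0Z$ is normalized by all $X_{ij}(1)$ and $X_{ij}(u)$, which generate $\St_5(\mathcal B)$. Hence $K\subset K_0Z$.
\end{proof}

\begin{proposition}\label{prop_upper}
The group $N$ is locally finite. For each $1\le p<\infty$, we have $\log\Fol_p(r)\le CF(Cr)$.
\end{proposition}

\begin{proof}
Let $|\delta|$ be the maximum norm on $Q=\Z^{16}$. Let $N_r$ be generated by the elements $\delta s\delta^{-1}$ with $s\in S\cap N$ and $|\delta|\le r$. These subgroups exhaust $N$. For $L=Cr$, the group $N_r$ lies in the image of
\[
 \bigl(\cO(L)^{\otimes4}\otimes J(L)\bigr)^5\rtimes\St_5(\cR(L)).
\]
Since $\dim V(L)\le CL^2$, Lemmas~\ref{le_growth} and~\ref{le_order} give
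\[
 \log|N_r|\le CL^4\dim J(L)+CL^2\dim\cR(L)\le CF(Cr).
\]

For $g\in N$ and $\delta\in Q$, put $f(g\delta)=\chi_{N_r}(g)\,(r-|\delta|)_+$. As $g\delta s=g(\delta s\delta^{-1})\delta$, this function is invariant under right multiplication by $S\cap N$. The other generators change only $\delta$. Hence $\|\nabla f\|_p\le Cr^{-1}\|f\|_p$, while $|\operatorname{supp}f|\le(2r+1)^{16}|N_r|$.
\end{proof}

\subsection{The lower bound}

\begin{proposition}\label{prop_lower}
There is a constant $C$ such that $\log\Fol_1(CL)\ge F_*(L)$ for every $L=q^k$.
\end{proposition}

\begin{proof}
By the co-area formula, there is a nonempty set $U$ with $|U|\le\Fol_1(r)$ and $|Us\triangle U|\le|U|/r$ for all $s\in S$. Put $\|g\|_U=|Ug\triangle U|/|U|$. This function is symmetric and subadditive, so it is at most the word length of $g$ divided by $r$.

If $f$ is a polynomial of degree less than $L$, Horner's rule writes $X_{ij}(a_1(f))$ and $X_{ij}(a_2(f))$ as words of length at most $CL$. By Lemma~\ref{le_machine}(1), choose such a polynomial $\xi\in\mathcal W$ with $\langle\xi\rangle=\sigma^k$. Then (R2), \eqref{eq_entry}, \eqref{eq_loop} and Lemma~\ref{le_machine}(5) give
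\[
 x_{2k}=a_1(\xi)a_2(\xi)\,e_0\,a_3a_4.
\]
By \eqref{St3}, it follows that $\|X_{ij}(x_{2k})\|_U\le CL/r$ for $i\ge1$.

Let $\St_5(\F[x])$ act on $\ell^2(G)$ by right translation, through $x\mapsto x_{2k}$. Its generators $X_{ij}(1),X_{ij}(x)$ move the unit vector $|U|^{-1/2}\chi_U$ by at most $(CL/r)^{1/2}$. By (F3), this vector lies within $C(L/r)^{1/2}$ of an invariant vector, with $C$ independent of $k$. Thus
\begin{equation}\label{eq_T}
 \|X_{23}(y)\|_U\le CL/r\qquad\text{for every }y\in\F[x_{2k}]\subset A^+.
\end{equation}

For $\mathbf n\in\{0,\dots,L-1\}^6$, put $\pi=z^{n_1}\otimes\dots\otimes z^{n_4}\in P$ and
\[
 K_{\mathbf n}=\bigl\{X_{01}\bigl(\pi\otimes\mathbf1\,y\,a_1(z^{n_5})a_2(z^{n_6})\bigr):y\in\F[x_{2k}]\bigr\}.
\]
By Lemma~\ref{le_model}, these $L^6$ groups have order $q^{m(2k)+1}$ and generate their direct product. The displayed element is an iterated commutator of
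\[
 X_{02}(\pi\otimes\mathbf1),\qquad X_{23}(y),\qquad X_{34}(a_1(z^{n_5})),\qquad X_{41}(a_2(z^{n_6})).
\]
The second factor is controlled by \eqref{eq_T}, and the others have word length at most $CL$. Hence $\|g\|_U\le C_0L/r$ for every $g\in K_{\mathbf n}$. Take $r=2C_0L$. Lemma~\ref{le_entropy} then gives
\[
 \log|U|\ge\tfrac34L^6m(2k)\log q\ge F_*(L).\qedhere
\]
\end{proof}

\subsection{Proofs of the main results}

\begin{proof}[Proof of Theorem~\ref{thm_group}]
Propositions~\ref{prop_fp} and~\ref{prop_upper} give the finite presentation, the local finiteness of $N$, and the upper bounds. Proposition~\ref{prop_lower}, monotonicity and \eqref{SC} give the lower bound for $p=1$. By H\"older's inequality,
\[
 \|\nabla|f|^p\|_1\le C_p\|f\|_p^{p-1}\|\nabla f\|_p.
\]
Hence $\Fol_1(r)\le\Fol_p(C_pr)$, and the lower bound holds for every $p$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm_main}]
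Assume (i), and take $G$ from Theorem~\ref{thm_group}. Being finitely presented, $G$ is the fundamental group of a closed smooth manifold of any given dimension at least four. Choose any metric on that manifold. Lemmas~\ref{le_transfer} and~\ref{le_heat} give (ii), (iii) and the final assertion.

Conversely, assume (ii) or (iii). By the same lemmas, the deck group satisfies $\log\Fol_p\simeq F$ for $p=1$ or $p=2$. This group is finitely presented and amenable, so Lemma~\ref{le_necessary} gives (i).
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor_exponent}]
Take $F(r)=r^\alpha$. The heat kernel exponent in Theorem~\ref{thm_main} is $\gamma=\alpha/(\alpha+2)$, which is right-computable exactly when $\alpha$ is. If $\alpha$ is right-computable, then $F$ is upper semicomputable. Conversely, suppose \eqref{SC} holds. There are integers $C$ and $r_0\ge2$ such that $r^\alpha\le CF_*(r)\le C^2r^\alpha$ for $r\ge r_0$. A rational $y$ then exceeds $\alpha$ if and only if $CF_*(r)<r^y$ for some integer $r\ge r_0$. This condition is recursively enumerable.
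\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor_Gromov}]
We may assume that $f\ge1$ is non-decreasing, and extend it linearly between integers. The function $F(r)=r^7f(r^2)$ is admissible and satisfies \eqref{SC}. The group of Theorem~\ref{thm_group} is elementary amenable, and for large $r$ it satisfies $\log\Fol_1(r)\ge cF(cr)\ge f(r)$.
\end{proof}

\appendix
\section{Commutator calculus}

We prove the presentation used in Proposition~\ref{prop_fp}, following the method of Krsti\'c and McCool \cite{KM}.

\begin{lemma}\label{le_appendix}
Let $N'$ be generated by the symbols $X_{ij}(y)$, $y\in W_{ij}$, subject to \eqref{St1}, \eqref{St2}, and the relations \eqref{St3} in which one argument is the scalar $1$. The natural map $N'\to\widetilde N$ is an isomorphism.
\end{lemma}

\begin{proof}
We start with an identity valid in any group. Let $u=[a,b]$ and $v=[b,c]$. Suppose that $a$ commutes with $c$, and that $v$ commutes with $u$ and $c$. Then
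\[
 ava^{-1}=[ub,c]=uvu^{-1}[u,c]=[u,c]v,
\]
and therefore
\begin{equation}\label{eq_identity}
 [a,v]=[u,c].
\end{equation}

Fix bases of $V$ and $P$. They give bases of monomials in $T(V)$ and $P\otimes T(V)$. The degree of a monomial is its number of letters, including the letter from $P$. By induction on $d\ge1$, we define $X_{ij}(w)\in N'$ for monomials of degree at most $d$, so that \eqref{St3} holds in total degree at most $d$. The case $d=1$ is given.

At every stage, \eqref{St2} holds for all the elements already defined. To see this, induct on the total degree. If both arguments have degree at most one, it is a defining relation. Otherwise, by symmetry, factor the first argument as $w'w''$ with both factors of positive degree. Choose $n\in\{1,\dots,5\}\setminus\{i,j,k,l\}$. Then $X_{ij}(w'w'')=[X_{in}(w'),X_{nj}(w'')]$, and both entries commute with the given element $X_{kl}(y')$ by induction. This argument uses only factorizations into monomials of positive degree.

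Now let $w=w_1w_2w_3$ have degree $d+1$, with $w_1,w_3$ of positive degree and possibly $w_2=1$. For distinct $i,j,k,l$, apply \eqref{eq_identity} to $a=X_{ij}(w_1)$, $b=X_{jk}(w_2)$ and $c=X_{kl}(w_3)$. It gives
\begin{equation}\label{eq_cut}
 [X_{ij}(w_1),X_{jl}(w_2w_3)]=[X_{ik}(w_1w_2),X_{kl}(w_3)].
\end{equation}
The case $w_2=1$ shows that this commutator is independent of the middle index. The general case then shows that it is independent of the place where $w$ is cut. We define $X_{il}(w)$ to be its value.

By the earlier argument, \eqref{St2} now holds for arguments of degree at most $d+1$. We may therefore apply \eqref{eq_identity} again when $w_1=1$ or $w_3=1$ and the other two factors have positive degree. In these cases \eqref{eq_cut} gives the remaining relations \eqref{St3} of total degree $d+1$. This completes the induction.

Each commutator in \eqref{St3} commutes with both of its entries. It follows inductively that $X_{ij}(w)^q=1$. We can thus define
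\[
 X_{ij}\Bigl(\sum_w\lambda_ww\Bigr)=\prod_wX_{ij}(w)^{\lambda_w}\qquad(\lambda_w\in\F).
\]
Relations \eqref{St1} and \eqref{St2} hold, and \eqref{St3} extends by bilinearity. This defines a homomorphism $\widetilde N\to N'$ inverse to the natural map.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Abels} H. Abels, An example of a finitely presented solvable group, in \emph{Homological Group Theory}, London Math. Soc. Lecture Note Ser. 36, 1979, 205--211.

\bibitem{Alex} G. Alexopoulos, A lower estimate for central probabilities on polycyclic groups, \emph{Canad. J. Math.} 44 (1992), 897--910.

\bibitem{BCLS} D. Bakry, T. Coulhon, M. Ledoux and L. Saloff-Coste, Sobolev inequalities in disguise, \emph{Indiana Univ. Math. J.} 44 (1995), 1033--1074.

\bibitem{Bau} G. Baumslag, A finitely presented metabelian group with a free abelian derived group of infinite rank, \emph{Proc. Amer. Math. Soc.} 35 (1972), 61--62.

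\bibitem{BGS} G. Baumslag, D. Gildenhuys and R. Strebel, Algorithmically insoluble problems about finitely presented solvable groups, Lie and associative algebras. I, \emph{J. Pure Appl. Algebra} 39 (1986), 53--94.

\bibitem{BS} R. Bieri and R. Strebel, Valuations and finitely presented metabelian groups, \emph{Proc. London Math. Soc.} 41 (1980), 439--464.

\bibitem{BZ} J. Brieussel and T. Zheng, Speed of random walks, isoperimetry and compression of finitely generated groups, \emph{Ann. of Math.} 193 (2021), 1--105.

\bibitem{Cav} M. Cavaleri, F\o lner functions and the generic word problem for finitely generated amenable groups, \emph{J. Algebra} 511 (2018), 388--404.

\bibitem{Cou} T. Coulhon, Sobolev inequalities on graphs and on manifolds, in \emph{Harmonic Analysis and Discrete Potential Theory}, Plenum, 1992, 207--214.

\bibitem{CG} T. Coulhon and A. Grigor'yan, On-diagonal lower bounds for heat kernels and Markov chains, \emph{Duke Math. J.} 89 (1997), 133--199.

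\bibitem{CSC} T. Coulhon and L. Saloff-Coste, Isop\'erim\'etrie pour les groupes et les vari\'et\'es, \emph{Rev. Mat. Iberoamericana} 9 (1993), 293--314.

\bibitem{Er03} A. Erschler, On isoperimetric profiles of finitely generated groups, \emph{Geom. Dedicata} 100 (2003), 157--171.

\bibitem{Er06} A. Erschler, Piecewise automatic groups, \emph{Duke Math. J.} 134 (2006), 591--613.

\bibitem{EJ} M. Ershov and A. Jaikin-Zapirain, Property (T) for noncommutative universal lattices, \emph{Invent. Math.} 179 (2010), 303--347.

\bibitem{Gri} A. Grigor'yan, Heat kernel upper bounds on a complete non-compact manifold, \emph{Rev. Mat. Iberoamericana} 10 (1994), 395--452.

\bibitem{Gro81} M. Gromov, Groups of polynomial growth and expanding maps, \emph{Publ. Math. IH\'ES} 53 (1981), 53--73.

\bibitem{Gro08} M. Gromov, Entropy and isoperimetry for linear and non-linear group actions, \emph{Groups Geom. Dyn.} 2 (2008), 499--593.

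\bibitem{He} D. He, Isoperimetric inequality on manifolds with quadratically decaying curvature, arXiv:2506.13365.

\bibitem{HM} M. Hochman and T. Meyerovitch, A characterization of the entropies of multidimensional shifts of finite type, \emph{Ann. of Math.} 171 (2010), 2011--2038.

\bibitem{vdK} W. van der Kallen, Injective stability for $K_2$, \emph{Ann. Sci. \'Ecole Norm. Sup.} 9 (1976), 503--515.

\bibitem{Kh} O. Kharlampovich, A finitely presented solvable group with unsolvable word problem, \emph{Izv. Akad. Nauk SSSR Ser. Mat.} 45 (1981), 852--873.

\bibitem{KM} S. Krsti\'c and J. McCool, Presenting $\mathrm{GL}_n(k\langle T\rangle)$, \emph{J. Pure Appl. Algebra} 141 (1999), 175--183.

\bibitem{Mil} J. Milnor, \emph{Introduction to Algebraic $K$-Theory}, Ann. of Math. Studies 72, Princeton Univ. Press, 1971.

\bibitem{Pit} C. Pittet, F\o lner sequences in polycyclic groups, \emph{Rev. Mat. Iberoamericana} 11 (1995), 675--685.

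\bibitem{PSC} C. Pittet and L. Saloff-Coste, Amenable groups, isoperimetric profiles and random walks, in \emph{Geometric Group Theory Down Under}, de Gruyter, 1999, 293--316.

\bibitem{SZ} L. Saloff-Coste and T. Zheng, Isoperimetric profiles and random walks on some groups defined by piecewise actions, arXiv:2008.12872.

\bibitem{SBR} M. Sapir, J.-C. Birget and E. Rips, Isoperimetric and isodiametric functions of groups, \emph{Ann. of Math.} 156 (2002), 345--466.

\end{thebibliography}

\end{document}
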